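\documentclass[12pt, notitlepage]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\rig}{\mathrm{rig}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\disc}{disc}

\begin{document}

\title[Specialization of algebraic cycles]{A larger sieve for differential equations and polynomial bounds for the specialization of algebraic cycles}
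\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a one-parameter family $X_t$ of smooth projective varieties over $\Q$. How far must one look for an integer $t$ at which the geometric Picard number takes its generic value? The known arguments pass through $\ell$-adic monodromy, and lose at least an exponential in the Betti numbers. We obtain a bound which is polynomial in the Betti numbers and in the degree and logarithmic height of the family. For example, every Lefschetz pencil of surfaces of degree $d\geq 4$ with integer coefficients at most $H$ has a member of Picard number one with $t\ll d^{24}\log^2(dH)$. Similar bounds hold for cycles of any codimension and for endomorphisms of abelian varieties. The proof rests on a form of the larger sieve for solutions of linear differential equations.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $[B]$ is the set of positive integers up to $B$, where $B\geq 2$ is an integer, and $p$ is a prime. We write $\rho(Y)$ for the Picard number of a smooth projective variety $Y$ over an algebraic closure of its ground field. Our subject is the quantitative side of the following theorem of Andr\'e \cite{And96}, which extends work of Terasoma \cite{Ter85} on complete intersections.

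\begin{theorem}[Specialization of Picard numbers]\label{thm:andre}
Let $X\to U$ be a smooth projective family over a nonempty open subset of the affine line over $\Q$, with generic fibre $X_\eta$. Then $\rho(X_t)=\rho(X_\eta)$ for infinitely many integers $t$.
\end{theorem}

See \cite{MP12} for a $p$-adic approach to such statements. Cadoret and Tamagawa \cite{CT12} showed that only finitely many rational $t$ are exceptional, but their proof uses Faltings' theorem and gives no bound for the exceptions. How large can the first good value of $t$ be?

The proof of Theorem \ref{thm:andre} applies Hilbert's irreducibility theorem to a cover of $U$ made from the $\ell$-adic monodromy group. Effective forms of Hilbert's theorem are available \cite{SZ95,PS22,CDHNV23}. However, if $b$ is the relevant Betti number, the degree of this cover is typically exponential in $b^2$, and so any bound which grows with a power of that degree is exponential as well. The same loss occurs when one sieves by conditions modulo $\ell$, as in \cite{EEHK09}. We show that it can be avoided for every family.

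To state the result we need to measure the size of a family. Let $D\in\Z[z]$ have degree $m\geq 1$, and let $h$ be the logarithm of the largest absolute value of its coefficients. Let
\begin{equation}\label{eq:family}
\mathcal{X}\longrightarrow\Spec\Z[z,1/D]
\end{equation}
be smooth and projective with geometrically connected fibres, and let $X\to U$ be its base change to $\Q$. We call $D$ a \emph{denominator} for a connection on $U$ if, in some basis over $\Q(z)$, the horizontal sections are the solutions of $Dy'=Ay$ for a matrix $A$ with entries in $\Z[z]$. No bound on $A$ is required. Every smooth projective geometrically connected variety over $\Q(z)$ has a model \eqref{eq:family} in which $D$ is a denominator for its Gauss--Manin connection. For $b\geq 1$ put
\[ C(b)=b^2(b^2+m^2+mh). \]
Implied constants are absolute unless we say otherwise.

\begin{theorem}[Polynomial bound for the specialization of cycles]\label{thm:main}
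Let $b$ be the sum of the even Betti numbers of the fibres of \eqref{eq:family}, and suppose that $D$ is a denominator for the Gauss--Manin connection on the even cohomology. Then for all but
\begin{equation}\label{eq:main}
O\big((C(b)+b^2m\log B)B^{1/2}\big)
\end{equation}
integers $t\in[B]$, we have $D(t)\neq 0$ and the class of every algebraic cycle on $X_t\otimes\C$ has finite orbit under monodromy. For these $t$ we have $\rho(X_t)=\rho(X_\eta)$. The least such $t$ is $O(C(b)^2)$.
\end{theorem}

There is no hypothesis on the monodromy group. For hypersurfaces a denominator can be written down by linear algebra, and we obtain an effective Noether--Lefschetz theorem over $\Q$.

\begin{corollary}[Pencils of surfaces]\label{cor:pencil}
Let $F_0,F_1\in\Z[x_0,\dots,x_3]$ be forms of degree $d\geq 2$ with coefficients at most $H$ in absolute value. Suppose that the generic member $X_\eta$ of the pencil $F_0+zF_1=0$ is smooth. Then for all but $O(d^{12}B^{1/2}\log(dHB))$ integers $t\in[B]$, the surface $X_t$ is smooth and $\rho(X_t)=\rho(X_\eta)$. The least such $t$ is $O(d^{24}\log^2(dH))$.
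\end{corollary}

Recall that $\rho(X_\eta)=1$ for a Lefschetz pencil with $d\geq 4$. Particular surfaces over $\Q$ of Picard number one were found by Shioda \cite{Shi81} and van Luijk \cite{vL07}. Corollary \ref{cor:pencil} implies that this behavior is already typical when the coefficients have size $d^{25}$.

\begin{corollary}[Surfaces with small coefficients]\label{cor:random}
Let $d\geq 4$. Among the forms of degree $d$ in four variables with integer coefficients in $[-B,B]$, all but a proportion $O(d^{12}B^{-1/2}\log(dB))$ define a smooth surface of Picard number one.
\end{corollary}

For abelian varieties we can replace algebraic cycles by Hodge classes.

\begin{theorem}[Families of abelian varieties]\label{thm:abelian}
Suppose that \eqref{eq:family} is an abelian scheme of dimension $g\geq 1$ or a family of curves of genus $g\geq 1$, and that $D$ is a denominator for $H^1_{\dR}(X/U)$. Let $q\geq 1$ and $b=(2g)^{2q}$. Then, with a number of exceptions bounded by \eqref{eq:main}, every $t\in[B]$ satisfies $D(t)\neq 0$ and has the property that all Hodge classes in $H^1(X_t(\C),\Q)^{\otimes 2q}$ have finite orbit under monodromy.
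\end{theorem}

The case $q=1$ says that the geometric endomorphism algebra does not grow under specialization. This question was studied by Masser \cite{Mas96} using isogeny estimates, and by Ellenberg, Elsholtz, Hall and Kowalski \cite{EEHK09} using the larger sieve. The latter work is the closest to ours, since it keeps track of the dependence on $g$. For the Jacobians $J_t$ of the curves
\begin{equation}\label{eq:hyper}
y^2=f(x)(x-t),\qquad \deg f=2g,
\end{equation}
it bounds the number of geometrically non-simple fibres of height at most $B$ by a quantity of the shape $(g\log 2B)^{O(g^2)}$. That is much stronger than our bound when $g$ is fixed and $B\to\infty$, but it is nontrivial only when $\log B\gg g^2\log g$. The next result is nontrivial once $B$ exceeds a fixed power of $g\log 2H$.

\begin{corollary}[Hyperelliptic Jacobians]\label{cor:hyper}
Let $f\in\Z[x]$ have degree $2g\geq 2$, no repeated roots, and coefficients at most $H$ in absolute value. Then $\End(J_t\otimes\overline{\Q})=\Z$ for all but $O(g^{8}B^{1/2}\log(HB))$ integers $t\in[B]$. The Mumford--Tate group of $J_t$ is $\mathrm{GSp}_{2g}$ for all but $O(g^{16}B^{1/2}\log(HB))$ of them.
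\end{corollary}

Let us say where the method comes from. Gallagher's larger sieve \cite{Gal71} bounds a set which occupies few residue classes modulo many primes. For primes of polynomial size we do not know how to show that the exceptional $t$ miss any residue class. We therefore attach to each exceptional $t$ a solution of a differential equation, and count a residue class with a weight, namely the dimension spanned by its solutions. The resulting inequality (Theorem \ref{thm:sieve}) is proved with an interpolation determinant. It draws on the determinant method of Bombieri--Pila, Heath-Brown and Salberger \cite{BP89,Hea02,Sal23}, on Laurent's determinants \cite{Lau94}, and on the theory of $G$-functions \cite{Bom81,And89}. The classes to which we apply it are essentially the absolutely Tate classes of Ogus \cite{Ogu82}.

Section \ref{sec:statements} contains a general theorem about such classes and the deduction of Theorems \ref{thm:main} and \ref{thm:abelian} from it. The sieve is developed in Section \ref{sec:sieve}, which uses no geometry, and the general theorem is proved in Section \ref{sec:proof}. The three corollaries are proved in Section \ref{sec:families}. Section \ref{sec:remarks} discusses sharpness and the limits of the method.

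\section{A general statement and plan of the proof}\label{sec:statements}

Fix a family \eqref{eq:family}. By a \emph{Gauss--Manin system} we mean a connection $W$ on $U$ obtained from the $H^i_{\dR}(X/U)$ by direct sums, tensor products, duals and Tate twists. Weights are assigned as usual, so that $H^i(q)$ has weight $i-2q$. Such a connection has regular singularities and quasi-unipotent local monodromy \cite{Kat70}. Its monodromy representation is defined over $\Q$ and is semisimple \cite{Del71}.

Suppose that $D$ is a denominator for $W$. The basis in the definition is then a basis at every point of $U$. Indeed, the matrix comparing it with a basis over $U$ satisfies a linear differential equation without singularities on $U$, and so does the inverse matrix. Note also that $D$ is a denominator for all tensor constructions on $W$.

Let $t$ be an integer with $D(t)\neq 0$, and let $p\nmid D(t)$. Then $X_t$ has good reduction at $p$. The comparison with crystalline cohomology \cite{BO83} gives a linear Frobenius operator $\varphi_{t,p}$ on $W_t\otimes\Q_p$, where a twist by $q$ multiplies Frobenius by $p^{-q}$. We call a vector in the $\Q$-vector space $W_t$ a \emph{Frobenius class} if it is fixed by $\varphi_{t,p}$ for every $p\nmid D(t)$.

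\begin{theorem}[Specialization of Frobenius classes]\label{thm:general}
Let $W$ be a Gauss--Manin system of rank $r$ and weight zero, for which $D$ is a denominator. The number of $t\in[B]$ with $D(t)\neq 0$ such that $W_t$ contains a Frobenius class not fixed by monodromy is
\[ O\big(r(r+m^2+mh+m\log B)B^{1/2}\big). \]
\end{theorem}

A cycle on $X_t$ may be defined only over a very large number field, and then its class is not a Frobenius class. We get around this by passing to the projector onto the space of all cycle classes.

\begin{proof}[Proof of Theorem \ref{thm:main} assuming Theorem \ref{thm:general}]
Let $V=\bigoplus_q H^{2q}_{\dR}(X/U)(q)$, with the Poincar\'e pairing. Let $L$ be the cup product with a relatively ample class, and let $L^*$ be the dual Lefschetz operator. Fix an integer $t$ with $D(t)\neq 0$. Let $\Sigma$ be the smallest subspace of the even rational cohomology of $X_t(\C)$ which contains the algebraic classes and is stable under $L$ and $L^*$. Then
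\[ \Sigma=\bigoplus_{q,j}L^j\Pi_q, \]
where $\Pi_q$ is a space of primitive rational classes of type $(q,q)$. By the Hodge--Riemann relations the Lefschetz form is definite on each $\Pi_q$. Hence the Poincar\'e pairing is nondegenerate on $\Sigma$.

Every cycle over $\C$ is algebraically equivalent to one over $\overline{\Q}$. The de Rham classes of the latter are permuted by Galois conjugation, and $L,L^*$ are defined over $\Q$. By descent there is a subspace $S\subset V_t$ with $S\otimes\C=\Sigma\otimes\C$. Let $e\in\End(V_t)$ be the orthogonal projector onto $S$.

We claim that $e$ is a Frobenius class. Let $p\nmid D(t)$. The $p$-adic \'etale cohomology of $X_t$ is a crystalline representation of the Galois group of $\Q_p$, the functor $D_{\mathrm{cris}}$ takes it to crystalline cohomology, and the comparison isomorphism over $B_{\dR}$ respects cup products and cycle classes \cite{Fal89,Tsu02}. The subspace $\Sigma\otimes\Q_p$ is Galois stable, and hence crystalline. The comparison isomorphism commutes with $L$, and therefore with $L^*$, so it carries $\Sigma\otimes B_{\dR}$ onto $S\otimes B_{\dR}$. Taking Galois invariants gives
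\[ S\otimes\Q_p=D_{\dR}(\Sigma\otimes\Q_p)=D_{\mathrm{cris}}(\Sigma\otimes\Q_p). \]
This space is stable under $\varphi_{t,p}$. So is its orthogonal complement, since $\varphi_{t,p}$ preserves the pairing. The claim follows.

If $e$ is fixed by monodromy, then monodromy preserves $\Sigma$ and each $\Pi_q$. It preserves a lattice and a definite form in $\Pi_q$, so it acts on $\Sigma$ through a finite group. Thus the bound \eqref{eq:main} follows from Theorem \ref{thm:general} with $W=\End(V)$ and $r=b^2$, since $D$ has at most $m$ zeros.

Suppose that a divisor class on $X_t$ has finite orbit. After a finite base change it is invariant. By the global invariant cycle theorem \cite{Del71} and the semisimplicity of polarized Hodge structures, it is then the restriction of a rational $(1,1)$-class on a smooth compactification of the total space. By the Lefschetz $(1,1)$-theorem it is the specialization of a rational divisor class on the geometric generic fibre. Specialization is injective on these classes, so $\rho(X_t)=\rho(X_\eta)$ when all orbits are finite.

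Finally, $b^2m\log C(b)\ll C(b)$. Hence \eqref{eq:main} is less than $B$ when $B$ is a sufficiently large constant times $C(b)^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:abelian} assuming Theorem \ref{thm:general}]
Let $V=H^1_{\dR}(X/U)^{\otimes 2q}(q)$, with the pairing given by a polarization. For curves we identify $H^1$ with that of the Jacobian. Let $\Sigma$ be the space of Hodge classes in the fibre at $t$. The pairing is definite on $\Sigma$.

By Deligne's theorem \cite{Del82} these classes are absolute Hodge. In particular their de Rham components are defined over $\overline{\Q}$, and Galois conjugation permutes both their de Rham and their \'etale components. By a theorem of Blasius \cite{Bla94}, the $p$-adic comparison isomorphism matches the two components. These are the properties of $\Sigma$ used in the preceding proof. So the orthogonal projector onto $\Sigma\otimes\C$ is a Frobenius class in $\End(V_t)$, and monodromy acts on $\Sigma$ through a finite group whenever it fixes this projector. Now apply Theorem \ref{thm:general} to $\End(V)$.
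\end{proof}

Here is the plan for Theorem \ref{thm:general}. A Frobenius class at $t$ is the initial value of a solution $y_t$ of the differential equation, and $y_t$ converges on the $p$-adic residue disc of $t$. The solutions coming from a given residue class all lie in the fixed space of one Frobenius operator. Once the trivial part of $W$ is removed, the traces of Frobenius have average close to zero, so this fixed space has on average at most about half the full dimension. Only a first moment is needed, and it is available as soon as $p$ exceeds $m^2$. Occupying half of the dimensions turns out to have the same effect as occupying half of the residue classes in Gallagher's sieve, and this gives the exponent $1/2$.

\section{A larger sieve for differential equations}\label{sec:sieve}

In this section $D\in\Z[z]$ is any nonzero polynomial, $A$ is any $r\times r$ matrix over $\Z[z]$, and $G=A/D$. A \emph{submodule} is a $\Q(z)$-subspace $W'\subset\Q(z)^r$ stable under $\nabla w=w'-Gw$. Its lattice $W'\cap\Q[z]^r$ is a direct summand of $\Q[z]^r$, and $W'_t\subset\Q^r$ denotes the space of values of this lattice at $t$. If $D(t)\neq 0$, then $\nabla$ has no pole on the lattice at $t$. A power series solution of $y'=Gy$ with initial value in $W'_t$ therefore lies in the span of the lattice over $\Q[[z-t]]$.

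Define $G_0=I$ and $G_{j+1}=G_j'+G_jG$, so that $y^{(j)}=G_jy$ for every solution $y$. By induction, $D^jG_j$ has entries in $\Z[z]$. Let $q_s$ be the least positive integer such that $q_sD^jG_j/j!$ has entries in $\Z[z]$ for all $j\leq s$. Put
\[ \sigma=\limsup_{s\to\infty}\frac{\log q_s}{s},\qquad
\Lambda=2+2\max_{|z|\leq B+1}\big(|D(z)|+|D'(z)|\big). \]

Let $T\subset[B]$ be a set of $M\geq 1$ integers at which $D$ does not vanish. For each $t\in T$ let $v_t\in\Q^r$ be a nonzero vector, and let $y_t\in\Q[[z-t]]^r$ be the solution with $y_t(t)=v_t$. We say that these vectors are \emph{balanced} in a submodule $W'$ of rank $k$ if $v_t\in W'_t$ for all $t\in T$, and
\[ \#\{t\in T: v_t\in W''_t\}\leq \frac{M}{k}\rk W'' \]
for every submodule $W''\subset W'$.

Call a prime $p$ \emph{admissible} if $y_t$ converges on the disc $|z-t|_p<1$ for each $t\in T$ with $p\nmid D(t)$. Let $M_p$ be the number of such $t$. For $c\in\F_p$ with $D(c)\neq 0$, the $y_t$ with $t\equiv c\pmod p$ are then functions on a common disc. Let $\omega(p,c)$ be the dimension of their span over $\Q_p$, and set
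\[ \Omega_p=\sum_{c\in\F_p,\ D(c)\neq 0}\omega(p,c). \]

\begin{theorem}[Larger sieve for differential equations]\label{thm:sieve}
Suppose that $\sigma<\infty$ and that the $v_t$ are balanced in a submodule $W'$ of rank $k$. For every finite set $\cP$ of admissible primes,
\begin{equation}\label{eq:sieve}
\sum_{p\in\cP}\frac{k\log p}{\Omega_p}\left(\frac{M_p}{M}\right)^2
\leq\log(B+1)+\frac{2k}{M}\Big(\sigma+2\log\Lambda+\sum_{p\in\cP}\log p\Big),
\end{equation}
where terms with $M_p=0$ are read as zero.
\end{theorem}

For the scalar equation $y'=0$, the number $\Omega_p$ is the number of residue classes occupied by $T$, and \eqref{eq:sieve} is Gallagher's inequality up to constants.

For the rest of this section all the data above are fixed, and implied constants may depend on them. We introduce two parameters $J$ and $s$ which tend to infinity, so these constants disappear in the limit. After scaling we may assume that $v_t\in\Z^r$.

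Choose a set $\mathcal{I}\subset\{1,\dots,r\}$ of $k$ indices such that the corresponding coordinate functions form a basis of the dual of $W'$. The first lemma is a zero estimate of Shidlovsky's type; compare \cite{BB85}.

\begin{lemma}[Zero estimate]\label{lem:zero}
There is a constant $C_1\geq 0$, independent of $J$ and $s$, with the following property. Let $P\in\Q[z]^r$ be a nonzero row vector supported on $\mathcal{I}$, with entries of degree less than $J$. If $Py_t$ vanishes to order at least $s$ at $t$ for every $t\in T$, then $Ms\leq kJ+C_1$.
\end{lemma}

\begin{proof}
Put $P_0=P$ and $P_{j+1}=DP_j'+P_jA$. For every vector $w$ we have
\begin{equation}\label{eq:derive}
D\,(P_jw)'=P_{j+1}w+D\,P_j\nabla w.
\end{equation}
Let $\ell$ be the largest integer such that $P_0,\dots,P_{\ell-1}$ are linearly independent as functions on $W'$. Then $1\leq\ell\leq k$. Their common kernel $W''\subset W'$ has rank $k-\ell$ and is also annihilated by $P_\ell$. By \eqref{eq:derive} it is a submodule.

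Consider the $\ell\times k$ matrix of $P_0,\dots,P_{\ell-1}$ in a fixed basis of the lattice of $W'$. It has a nonzero $\ell\times\ell$ minor $R\in\Q[z]$, and $\deg R\leq\ell(J+O(1))$.

Let $t\in T$ satisfy $v_t\notin W''_t$. Over $\Q[[z-t]]$, the lattice of $W'$ has a basis consisting of $y_t$, a basis of the lattice of $W''$, and $\ell-1$ further vectors. In this basis our matrix has $k-\ell$ zero columns. Its column $(P_jy_t)_j$ vanishes to order at least $s-k$, by \eqref{eq:derive}. Hence all its $\ell\times\ell$ minors vanish to that order. This property does not depend on the basis, so $R$ vanishes to order at least $s-k$ at $t$.

Since the vectors are balanced, there are at least $M\ell/k$ such points $t$. We may assume $s\geq k$, and then $(M\ell/k)(s-k)\leq\ell(J+O(1))$. This proves the lemma.
\end{proof}

Given a large $J$, put $N=kJ$ and let $s$ be the least integer with $Ms>N+C_1$. Thus $N=Ms+O(1)$. Form the matrix with rows indexed by $(i,a)$, where $i\in\mathcal{I}$ and $0\leq a<J$, and columns indexed by $(t,j)$, where $t\in T$ and $0\leq j<s$, whose entry is
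\[ q_sD(t)^s\times\big(\text{the coefficient of }(z-t)^j\text{ in }z^ay_{t,i}(z)\big). \]
These entries are integers, because the $j$th Taylor coefficient of $y_t$ is $G_j(t)v_t/j!$. By Lemma \ref{lem:zero} the rows are linearly independent. Deleting $O(1)$ columns, we obtain an $N\times N$ matrix whose determinant $\Delta$ is a nonzero integer.

\begin{lemma}[Size of the determinant]\label{lem:size}
As $J\to\infty$,
\[ \log|\Delta|\leq\left(\frac{M^2}{2k}\log(B+1)+M(\sigma+2\log\Lambda)+o(1)\right)s^2. \]
\end{lemma}

\begin{proof}
Since $|D(t)|\geq 1$, the polynomial $D$ has no zero in the complex disc $|z-t|\leq 1/\Lambda$. So $y_t$ is holomorphic on that disc. By Cauchy's inequality and the bound $|D(t)|\leq\Lambda$, every entry in the row $(i,a)$ is $O(q_s\Lambda^{2s}(B+1)^a)$. Therefore
\[ \log|\Delta|\leq\tfrac12kJ^2\log(B+1)+N(\log q_s+2s\log\Lambda)+O(N\log N). \]
Now use $kJ=N=Ms+O(1)$.
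\end{proof}

\begin{lemma}[Divisibility of the determinant]\label{lem:div}
Let $p$ be admissible with $M_p>0$. As $J\to\infty$,
\[ \operatorname{ord}_p\Delta\geq\left(\frac{M_p^2}{2\Omega_p}-M-o(1)\right)s^2. \]
\end{lemma}

\begin{proof}
Fix $\epsilon\in(0,1)$. Let $c$ run over integer representatives of the residue classes which meet $T$ and satisfy $p\nmid D(c)$. Let $T_c$ be the part of $T$ in the class of $c$, and write $\omega_c=\omega(p,c)$. For $t\in T_c$ write
\[ y_t=\sum_{l=1}^{\omega_c}\lambda_{t,l}\,e_{c,l}, \]
where $e_{c,1},\dots,e_{c,\omega_c}$ is a fixed basis for the span of these solutions and $\lambda_{t,l}\in\Q_p$.

Let $\beta_{c,l,u}\in\Q_p^N$ be the column whose $(i,a)$ entry is the coefficient of $(z-c)^u$ in the $i$th coordinate of $z^ae_{c,l}(z)$. The series $e_{c,l}$ converges on the open unit disc about $c$, and $z^a$ has integral Taylor coefficients at $c$. Hence all entries of $\beta_{c,l,u}$ have valuation at least $-\epsilon u-O_\epsilon(1)$, uniformly in $J$. Apart from the integer factor $q_sD(t)^s$, the column $(t,j)$ of our matrix is the convergent sum
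\[ \sum_{l=1}^{\omega_c}\sum_{u\geq j}\lambda_{t,l}\binom{u}{j}(t-c)^{u-j}\beta_{c,l,u}. \]
The term $(l,u)$ has valuation at least $(1-\epsilon)u-s-O_\epsilon(1)$.

Expand $\Delta$ by multilinearity in all columns with $p\nmid D(t)$. The other columns are integral, and we leave them as they are. The class $c$ contributes $n_c=s|T_c|+O(1)$ columns. In a nonzero term of the expansion these use distinct pairs $(l,u)$, so the sum of their indices $u$ is at least
\[ \sum_{\nu=0}^{n_c-1}\left\lfloor\frac{\nu}{\omega_c}\right\rfloor=\frac{s^2|T_c|^2}{2\omega_c}+O(s). \]
It follows that
\[ \operatorname{ord}_p\Delta\geq(1-\epsilon)\frac{s^2}{2}\sum_c\frac{|T_c|^2}{\omega_c}-Ms^2-O_\epsilon(s). \]
By the Cauchy--Schwarz inequality the sum over $c$ is at least $M_p^2/\Omega_p$. Since $\epsilon$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sieve}]
Since $\Delta$ is a nonzero integer, we have $\sum_{p\in\cP}(\operatorname{ord}_p\Delta)\log p\leq\log|\Delta|$. Insert Lemmas \ref{lem:size} and \ref{lem:div}, divide by $M^2s^2/(2k)$, and let $J\to\infty$.
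\end{proof}

\section{Proof of Theorem \ref{thm:general}}\label{sec:proof}

Implied constants are again absolute. We identify $W$ with a system $Dy'=Ay$ as in Section \ref{sec:sieve}. Let $D_0$ be the primitive squarefree polynomial with the same roots as $D$, and let $\cN$ be the absolute value of the product of $2$, the leading coefficient of $D$, and $\disc D_0$. The Mahler measure of $D_0$ is at most that of $D$, so
\begin{equation}\label{eq:bad}
\log\cN\ll mh+m^2.
\end{equation}
For $p\nmid\cN$, the roots of $D_0$ and the point $\infty$ remain distinct modulo $p$.

For such a prime let $U_p=\Spec\F_p[z,1/D]$. If $E$ is a connection on $U\otimes\Q_p$, we write $E^\dagger$ for its extension to the Monsky--Washnitzer algebra of $U_p$. Fix an embedding $\iota:\overline{\Q}_p\to\C$. The following lemma collects what we need from $p$-adic cohomology.

\begin{lemma}[Rigid cohomology]\label{lem:rigid}
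Let $p\nmid\cN$.
\begin{enumerate}
\item $W^\dagger$ is an overconvergent $F$-isocrystal on $U_p$, with Frobenius structure $\Phi:F^*W^\dagger\to W^\dagger$. In particular, the solutions converge on the open unit disc about any point $\xi$ of a complete extension of $\Q_p$ with $|\xi|\leq 1$ and $|D(\xi)|=1$. The fibre $W^\dagger_c$ at $c\in U_p(\F_p)$ is the space of solutions on the residue disc of $c$. Evaluation at an integer $t\equiv c\pmod p$ carries its Frobenius $\varphi_c$ to $\varphi_{t,p}$.
\item At each closed point of $U_p$, every eigenvalue $\alpha$ of Frobenius on $W^\dagger$ satisfies $|\iota\alpha|=1$.
\item Suppose $p>r+1$, and let $E$ be a direct summand of $W\otimes\Q_p$, of its dual, or of $\End(W)\otimes\Q_p$. Then the natural map $H^j_{\dR}(U\otimes\Q_p,E)\to H^j_{\rig}(U_p,E^\dagger)$ is an isomorphism for every $j$.
\item Let $\mathcal{E}$ be an overconvergent $F$-isocrystal on $U_p$ with the property in (2), and suppose that $H^0_{\rig}(U_p,\mathcal{E}^\vee)=0$. Then
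\[ \Big|\sum_{c\in U_p(\F_p)}\iota\tr(\varphi_c\mid\mathcal{E}_c)\Big|\leq p^{1/2}\dim H^1_{\rig}(U_p,\mathcal{E}^\vee). \]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is Berthelot's theorem on liftable smooth proper families \cite{Ber86}, together with \cite{BO83}. Part (2) is the theorem of Katz and Messing \cite{KM74}, since $W$ has weight zero.

Part (3) is the comparison theorem of Baldassarri and Chiarellotto \cite{BC94}. It applies to an overconvergent connection with regular singularities which are distinct modulo $p$, whose exponents are $p$-integral rational numbers. Here the eigenvalues of local monodromy on $W$ are roots of unity of degree at most $r$ over $\Q$. Their orders have no prime factor above $r+1$, so the exponents of $W$, and hence of $E$, are $p$-integral.

In part (4), Poincar\'e duality \cite{Ked06a} shows that the compactly supported cohomology of $\mathcal{E}$ is concentrated in degree one, where it is dual to $H^1_{\rig}(U_p,\mathcal{E}^\vee)$. Its weights are at most one \cite{Ked06b}, and the trace formula \cite{ELS93} gives the estimate.
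\end{proof}

\begin{lemma}[Growth of denominators]\label{lem:sigma}
We have $\sigma\leq r+\log\cN$.
\end{lemma}

\begin{proof}
For every prime, $\operatorname{ord}_pq_s\leq\operatorname{ord}_ps!\leq s$. So the primes dividing $\cN$ contribute at most $s\log\cN$ to $\log q_s$.

Let $p\nmid\cN$, and write $|\cdot|$ for the $p$-adic Gauss norm. Then $|D|=1$ and $|G_i|\leq 1$ for all $i$. By Lemma \ref{lem:rigid}(1) the solutions converge on the generic open unit disc. In this situation the Dwork--Robba theorem (see Chapter IV, Section 3 of \cite{DGS94}) gives, for $j\geq 1$,
\[ |G_j/j!|\leq p^{(r-1)\lfloor\log j/\log p\rfloor}\max_{i<r}|G_i|. \]
These primes therefore contribute at most $(r-1)\log\operatorname{lcm}(1,\dots,s)=(r-1+o(1))s$.
\end{proof}

Since $W$ has regular singularities and semisimple monodromy, it is a semisimple connection over $\C$. Spaces of horizontal morphisms commute with extension of the constants, so $W$ is also semisimple over $\Q$ and over $\Q_p$. Hence
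\[ W=W^0\oplus W^1, \]
where $W^0$ is spanned by the horizontal sections of $W$ over $U$, and $W^1$ is the common kernel of the horizontal sections of $W^\vee$. This decomposition commutes with extension of the constants, and $W^1$ has no nonzero horizontal linear form.

\begin{proposition}[Fixed spaces of Frobenius on average]\label{prop:average}
Let $p\nmid\cN$ and $p>r+1$. Then $\Phi$ preserves the decomposition $W^\dagger=W^{0\dagger}\oplus W^{1\dagger}$. Moreover, for every submodule $W'\subset W^1$ of rank $k$,
\[ \sum_{c\in U_p(\F_p)}\dim\{y\in W'^{\dagger}_c:\varphi_cy=y\}\leq\frac{k}{2}\big(p+mp^{1/2}\big). \]
\end{proposition}

\begin{proof}
By Lemma \ref{lem:rigid}(3), the horizontal sections of $W^\dagger$ and of its dual are algebraic. Frobenius acts bijectively on these two spaces of sections. This gives the first assertion.

The submodule $W'$ need not be stable under Frobenius, so we pass to its largest stable part. Put $\mathcal{E}_0=W'^{\dagger}$ and
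\[ \mathcal{E}_{j+1}=\mathcal{E}_j\cap\Phi(F^*\mathcal{E}_j). \]
We claim that $\mathcal{E}_j=E_j^\dagger$ for a subconnection $E_j\subset W'\otimes\Q_p$. Suppose that this holds for $j$. By semisimplicity, $E_j$ is the image of a horizontal idempotent $\pi$ of $W\otimes\Q_p$. Then $\Phi(F^*\mathcal{E}_j)$ is the image of the horizontal idempotent $\Phi\circ F^*\pi\circ\Phi^{-1}$, which is algebraic by Lemma \ref{lem:rigid}(3). The functor $E\mapsto E^\dagger$ is exact, so it commutes with intersections, and the claim follows for $j+1$.

The sequence $E_j$ stabilizes at a connection $E$ of some rank $e\leq k$. We have $E^\dagger\subset\Phi(F^*E^\dagger)$, and equality holds because the ranks agree. So $E^\dagger$ is an $F$-isocrystal. On fibres we have $(\mathcal{E}_{j+1})_c=(\mathcal{E}_j)_c\cap\varphi_c(\mathcal{E}_j)_c$. Thus every vector of $W'^{\dagger}_c$ fixed by $\varphi_c$ lies in $E^\dagger_c$.

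For a complex number $\alpha$ of modulus one, $(1+\operatorname{Re}\alpha)/2$ is nonnegative, and it equals one at $\alpha=1$. Summing over the eigenvalues and using Lemma \ref{lem:rigid}(2), we find
\begin{equation}\label{eq:half}
\dim\{y\in W'^{\dagger}_c:\varphi_cy=y\}\leq\tfrac12\big(e+\operatorname{Re}\,\iota\tr(\varphi_c\mid E^\dagger_c)\big).
\end{equation}
Since $E$ is a direct summand of $W^1\otimes\Q_p$, we have $H^0_{\dR}(E^\vee)=0$. The connection $E^\vee$ has regular singularities, so its Euler characteristic is $e$ times that of $U(\C)$ \cite{Del70}. The latter is at least $1-m$, and hence $\dim H^1_{\dR}(E^\vee)\leq me$. Now sum \eqref{eq:half} over $c$ and apply parts (3) and (4) of Lemma \ref{lem:rigid}.
\end{proof}

We can now finish the proof of Theorem \ref{thm:general}. Let $T_0$ be the set to be counted, which we may assume to be nonempty. For each $t\in T_0$ choose a Frobenius class not fixed by monodromy, and let $v_t$ be its component in $W^1_t$. Every vector in $W^0_t$ is fixed by monodromy, so $v_t\neq 0$. By Proposition \ref{prop:average}, $v_t$ is fixed by $\varphi_{t,p}$ whenever $p>r+1$ and $p\nmid\cN D(t)$.

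Choose a nonzero submodule $W'\subset W^1$ for which the ratio
\[ \kappa=\frac{\#\{t\in T_0:v_t\in W'_t\}}{\rk W'} \]
is largest. This is possible because the ratio takes finitely many values. Let $T$ be the set in the numerator, and write $M=|T|$ and $k=\rk W'$. By maximality the vectors $v_t$ with $t\in T$ are balanced in $W'$. Comparing with $W^1$ itself gives
\begin{equation}\label{eq:kappa}
|T_0|\leq r\kappa.
\end{equation}

We have $\log\Lambda\ll h+m\log B$. By \eqref{eq:bad} and Lemma \ref{lem:sigma}, we may therefore choose
\[ Q\ll r+m^2+mh+m\log B \]
which exceeds each of $r+1$, $m^2$, $\sigma$, $\log\Lambda$ and $\log\cN$. In view of \eqref{eq:kappa}, it suffices to prove that $\kappa\ll QB^{1/2}$. We may assume that $\kappa>Q$.

Let $\cP$ be the set of primes $p\nmid\cN$ with $Q<p\leq\kappa$. They are admissible by Lemma \ref{lem:rigid}(1). If $t\in T$ reduces to $c\in U_p(\F_p)$, then $y_t$ lies in $W'^{\dagger}_c$ and is fixed by $\varphi_c$. So Proposition \ref{prop:average} gives $\Omega_p\leq k(p+mp^{1/2})/2$, and the term indexed by $p$ on the left of \eqref{eq:sieve} is at least
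\[ \frac{2\log p}{p}\left(1-\frac{m}{p^{1/2}}-\frac{2(M-M_p)}{M}\right). \]
The losses are bounded, since
\[ \sum_{p>Q}\frac{m\log p}{p^{3/2}}\ll\frac{m}{Q^{1/2}}\leq 1,\qquad
\sum_{p>Q,\ p\mid\cN}\frac{\log p}{p}\leq\frac{\log\cN}{Q}\leq 1, \]
and
\[ \sum_{p>Q}\frac{M-M_p}{M}\cdot\frac{\log p}{p}\leq\frac{1}{MQ}\sum_{t\in T}\log|D(t)|\leq 1. \]
By Mertens' estimate, the left side of \eqref{eq:sieve} is at least $2\log(\kappa/Q)-O(1)$. Since $M/k=\kappa>Q$, Chebyshev's estimate shows that the right side is at most $\log B+O(1)$. Hence $\kappa\ll QB^{1/2}$, and Theorem \ref{thm:general} is proved.

\section{Hypersurfaces and hyperelliptic curves}\label{sec:families}

It remains to find denominators for the families in the introduction.

\begin{lemma}[Denominators for pencils]\label{lem:pencil}
Let $n,d\geq 2$, and let $F=F_0+zF_1$ be a generically smooth pencil of hypersurfaces of degree $d$ in $\PP^n$, with integer coefficients at most $H$ in absolute value. There is a nonconstant $D\in\Z[z]$ with
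\[ m\ll_n d^n,\qquad h\ll_n d^n\log(dH), \]
such that $F=0$ is smooth over $\Z[z,1/D]$ and $D$ is a denominator for its cohomology in every degree.
\end{lemma}

\begin{proof}
For $1\leq j\leq n+1$, consider the linear map $(g_0,\dots,g_n)\mapsto\sum g_i\,\partial F/\partial x_i$ with values in the forms of degree $jd-n-1$. In monomial bases, its entries are polynomials in $z$ of degree at most one with coefficients at most $dH$. Choose a nonzero minor $\Delta_j$ of the largest possible size, with $\Delta_j=1$ if the map is zero. Let $\mathcal{B}_j$ be the set of monomials of degree $jd-n-1$ which do not index a row of this minor. Then $\mathcal{B}_j$ is a basis of the cokernel over $\Q(z)$. By Cramer's rule, if $R$ is a form of this degree over $\Z[z]$, then $\Delta_jR$ is the sum of a $\Z[z]$-combination of $\mathcal{B}_j$ and an expression $\sum g_i\,\partial F/\partial x_i$ with the $g_i$ over $\Z[z]$.

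Put $D=z\cdot n!\cdot\prod_j\Delta_j$. Each minor has size $O_n(d^n)$, which gives the bounds for $m$ and $h$. The Jacobian ring of a smooth form in characteristic zero vanishes in degrees above $(n+1)(d-2)$, so $\mathcal{B}_{n+1}$ is empty. Hence the partial derivatives of $F$ have no common zero wherever $\Delta_{n+1}$ is invertible, and this proves smoothness.

Let $\Theta=\sum(-1)^ix_i\,dx_0\wedge\cdots\wedge\widehat{dx_i}\wedge\cdots\wedge dx_n$. By Griffiths' theorem \cite{Gri69}, the residues of the forms $R\Theta/F^j$ with $R\in\mathcal{B}_j$ and $1\leq j\leq n$ are a basis for the primitive middle cohomology over $\Q(z)$. The derivative of such a form is $-jRF_1\Theta/F^{j+1}$. We express it in the basis by lowering the order of the pole, using Cramer's rule as above and the relation
\[ \Big(\sum g_i\frac{\partial F}{\partial x_i}\Big)\frac{\Theta}{F^{l+1}}\equiv\frac{1}{l}\Big(\sum\frac{\partial g_i}{\partial x_i}\Big)\frac{\Theta}{F^{l}} \]
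modulo exact forms. In the process we divide at most once by each $\Delta_l$ and at most once by each integer $l\leq n$. So $D$ is a denominator for the primitive part. The rest of the cohomology is spanned by powers of the hyperplane class, which are horizontal.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:pencil}]
Take $n=3$ in Lemma \ref{lem:pencil}. We have $b\ll d^3$, so $C(b)\ll d^{12}\log(dH)$. Now apply Theorem \ref{thm:main}.
\end{proof}

\begin{remark}
In the same way, for a pencil in $\PP^n$ all algebraic classes on $X_t$ have finite monodromy orbits, except for $O_n(d^{4n}B^{1/2}\log(dHB))$ integers $t\in[B]$.
\end{remark}

\begin{proof}[Proof of Corollary \ref{cor:random}]
Let $F_1=x_0^d+\cdots+x_3^d$, and let $n_d$ be the number of monomials of degree $d$. The singular forms make up a hypersurface $\delta=0$ of degree $\nu=4(d-1)^3$, which does not contain $F_1$. If $\delta(F+zF_1)$ has $\nu$ distinct roots, then the pencil through $F$ and $F_1$ is a Lefschetz pencil, and its generic member has Picard number one. The discriminant of $\delta(F+zF_1)$ with respect to $z$ is a polynomial in $F$ of degree at most $\nu^2$. It is nonzero, because a general line through $F_1$ meets the hypersurface transversally. It therefore vanishes for a proportion $O(d^6/B)$ of the forms $F$ in our box.

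The remaining forms lie on at most $4(2B+1)^{n_d-1}$ lines in the direction $F_1$, each of which gives a Lefschetz pencil. The forms of the box on such a line can be written as $F_0+tF_1$, with $t\in[2B+1]$ and with the coefficients of $F_0$ at most $B+1$. Apply Corollary \ref{cor:pencil} to each line.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hyper}]
Let $a$ be the leading coefficient of $f$, and put $D=2a\disc(f)f(z)$. The curve $y^2=f(x)(x-z)$ has a smooth projective model over $\Z[z,1/D]$. The forms $x^i\,dx/y$ with $0\leq i<2g$ are a basis for its first de Rham cohomology, and
\[ \frac{\partial}{\partial z}\,\frac{x^i\,dx}{y}=\frac12\cdot\frac{x^i-z^i}{x-z}\cdot\frac{dx}{y}+\frac{z^i}{2}\cdot\frac{dx}{(x-z)y}. \]
Differentiating $y/(x-z)$ with respect to $x$ gives the relation
\[ \frac{f(z)\,dx}{(x-z)y}\equiv\left(f'(x)-\frac{f(x)-f(z)}{x-z}\right)\frac{dx}{y}. \]
The polynomial on the right has integer coefficients and degree less than $2g$ in $x$. Hence $D$ is a denominator, with $m=2g$ and $h\ll g\log(2gH)$. The bound in Theorem \ref{thm:abelian} is then $O(g^8B^{1/2}\log(HB))$ for $q=1$, and $O(g^{16}B^{1/2}\log(HB))$ for $q=2$.

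The monodromy group of \eqref{eq:hyper} is Zariski dense in $\mathrm{Sp}_{2g}$; see Section 10.1 of \cite{KS99}. So is each of its subgroups of finite index, and thus a tensor with finite orbit is fixed by $\mathrm{Sp}_{2g}$. Write $V=H^1(J_t(\C),\Q)$, and identify $V$ with its dual by the polarization. If $t$ is not exceptional for $q=1$, then all Hodge classes in $\End(V)$ are scalars. This gives the first assertion.

Suppose that $t$ is not exceptional for $q=2$. The Lie algebra $\mathfrak{h}\subset\mathfrak{sp}(V)$ of the Hodge group is a nonzero Hodge substructure of $\End(V)$. The orthogonal projector onto it is a Hodge class in $V^{\otimes 4}$, so it is fixed by $\mathrm{Sp}_{2g}$. Thus $\mathfrak{h}$ is a nonzero ideal in the simple Lie algebra $\mathfrak{sp}(V)$. It follows that the Hodge group is $\mathrm{Sp}_{2g}$ and the Mumford--Tate group is $\mathrm{GSp}_{2g}$.
\end{proof}

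\section{Further remarks}\label{sec:remarks}

\subsection{Sharpness of the exponent}

The exponent $1/2$ in Theorem \ref{thm:general} cannot be lowered. Consider the quadrics $x_0^2-zx_1^2=x_2x_3$, and take $W=H^2_{\dR}(1)$. When $t$ is a square, both rulings of $X_t$ are defined over $\Q$, so their difference is a Frobenius class. Monodromy around $z=0$ changes its sign.

Theorem \ref{thm:main} is different in this respect, since for a fixed family the exceptional set is finite by \cite{CT12}. Its content lies in the range where $B$ is small compared with the degrees of the $\ell$-adic covers. We do not know whether the whole exceptional set has size polynomial in $b$, $m$ and $h$. We have not tried to optimize the powers of $d$ and $g$ in the corollaries.

\subsection{What the method does not give}

Our bounds show that most small $t$ are good, but they do not decide whether a given $t$ is good. In codimension greater than one, Theorem \ref{thm:main} shows that the algebraic classes on $X_t$ have finite monodromy. That they come from cycles on the geometric generic fibre is a case of the variational Hodge conjecture, which we do not address.

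Finally, the determinant $\Delta$ is an integer only because the vectors $v_t$ are rational in de Rham cohomology. An $\ell$-adic Tate class is not known to have such a counterpart. For this reason we obtain no polynomial bound for the least $t$ at which the $\ell$-adic Galois image is open in the generic one.

\begin{thebibliography}{CDHNV23}

\bibitem[And89]{And89} Y. Andr\'e, \emph{$G$-functions and geometry}, Vieweg, 1989.

\bibitem[And96]{And96} Y. Andr\'e, \emph{Pour une th\'eorie inconditionnelle des motifs}, Publ. Math. IH\'ES 83 (1996).

\bibitem[BC94]{BC94} F. Baldassarri and B. Chiarellotto, \emph{Algebraic versus rigid cohomology with logarithmic coefficients}, in Barsotti Symposium in Algebraic Geometry, Academic Press, 1994.

\bibitem[Ber86]{Ber86} P. Berthelot, \emph{G\'eom\'etrie rigide et cohomologie des vari\'et\'es alg\'ebriques de caract\'eristique $p$}, M\'em. Soc. Math. France 23 (1986).

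\bibitem[BO83]{BO83} P. Berthelot and A. Ogus, \emph{$F$-isocrystals and de Rham cohomology I}, Invent. Math. 72 (1983).

\bibitem[BB85]{BB85} D. Bertrand and F. Beukers, \emph{\'Equations diff\'erentielles lin\'eaires et majorations de multiplicit\'es}, Ann. Sci. \'Ecole Norm. Sup. 18 (1985).

\bibitem[Bla94]{Bla94} D. Blasius, \emph{A $p$-adic property of Hodge classes on abelian varieties}, in Motives, Proc. Sympos. Pure Math. 55, Part 2, 1994.

\bibitem[Bom81]{Bom81} E. Bombieri, \emph{On $G$-functions}, in Recent progress in analytic number theory, Vol. 2, Academic Press, 1981.

\bibitem[BP89]{BP89} E. Bombieri and J. Pila, \emph{The number of integral points on arcs and ovals}, Duke Math. J. 59 (1989).

\bibitem[CT12]{CT12} A. Cadoret and A. Tamagawa, \emph{A uniform open image theorem for $\ell$-adic representations, I}, Duke Math. J. 161 (2012).

\bibitem[CDHNV23]{CDHNV23} R. Cluckers, P. D\`ebes, Y. I. Hendel, K. H. Nguyen and F. Vermeulen, \emph{Improvements on dimension growth results and effective Hilbert's irreducibility theorem}, arXiv:2311.16871.

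\bibitem[Del70]{Del70} P. Deligne, \emph{\'Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lecture Notes in Math. 163, Springer, 1970.

\bibitem[Del71]{Del71} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971).

\bibitem[Del82]{Del82} P. Deligne, \emph{Hodge cycles on abelian varieties}, in Lecture Notes in Math. 900, Springer, 1982.

\bibitem[DGS94]{DGS94} B. Dwork, G. Gerotto and F. J. Sullivan, \emph{An introduction to $G$-functions}, Ann. of Math. Studies 133, Princeton, 1994.

\bibitem[EEHK09]{EEHK09} J. S. Ellenberg, C. Elsholtz, C. Hall and E. Kowalski, \emph{Non-simple abelian varieties in a family: geometric and analytic approaches}, J. London Math. Soc. 80 (2009).

\bibitem[ELS93]{ELS93} J.-Y. \'Etesse and B. Le Stum, \emph{Fonctions $L$ associ\'ees aux $F$-isocristaux surconvergents I}, Math. Ann. 296 (1993).

\bibitem[Fal89]{Fal89} G. Faltings, \emph{Crystalline cohomology and $p$-adic Galois representations}, in Algebraic analysis, geometry, and number theory, Johns Hopkins Univ. Press, 1989.

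\bibitem[Gal71]{Gal71} P. X. Gallagher, \emph{A larger sieve}, Acta Arith. 18 (1971).

\bibitem[Gri69]{Gri69} P. A. Griffiths, \emph{On the periods of certain rational integrals I, II}, Ann. of Math. 90 (1969).

\bibitem[Hea02]{Hea02} D. R. Heath-Brown, \emph{The density of rational points on curves and surfaces}, Ann. of Math. 155 (2002).

\bibitem[Kat70]{Kat70} N. M. Katz, \emph{Nilpotent connections and the monodromy theorem}, Publ. Math. IH\'ES 39 (1970).

\bibitem[KM74]{KM74} N. M. Katz and W. Messing, \emph{Some consequences of the Riemann hypothesis for varieties over finite fields}, Invent. Math. 23 (1974).

\bibitem[KS99]{KS99} N. M. Katz and P. Sarnak, \emph{Random matrices, Frobenius eigenvalues, and monodromy}, Amer. Math. Soc., 1999.

\bibitem[Ked06a]{Ked06a} K. S. Kedlaya, \emph{Finiteness of rigid cohomology with coefficients}, Duke Math. J. 134 (2006).

\bibitem[Ked06b]{Ked06b} K. S. Kedlaya, \emph{Fourier transforms and $p$-adic `Weil II'}, Compos. Math. 142 (2006).

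\bibitem[Lau94]{Lau94} M. Laurent, \emph{Linear forms in two logarithms and interpolation determinants}, Acta Arith. 66 (1994).

\bibitem[vL07]{vL07} R. van Luijk, \emph{K3 surfaces with Picard number one and infinitely many rational points}, Algebra Number Theory 1 (2007).

\bibitem[Mas96]{Mas96} D. W. Masser, \emph{Specializations of endomorphism rings of abelian varieties}, Bull. Soc. Math. France 124 (1996).

\bibitem[MP12]{MP12} D. Maulik and B. Poonen, \emph{N\'eron--Severi groups under specialization}, Duke Math. J. 161 (2012).

\bibitem[Ogu82]{Ogu82} A. Ogus, \emph{Hodge cycles and crystalline cohomology}, in Lecture Notes in Math. 900, Springer, 1982.

\bibitem[PS22]{PS22} M. Paredes and R. Sasyk, \emph{Effective Hilbert's irreducibility theorem for global fields}, arXiv:2202.10420.

\bibitem[Sal23]{Sal23} P. Salberger, \emph{Counting rational points on projective varieties}, Proc. London Math. Soc. 126 (2023).

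\bibitem[SZ95]{SZ95} A. Schinzel and U. Zannier, \emph{The least admissible value of the parameter in Hilbert's irreducibility theorem}, Acta Arith. 69 (1995).

\bibitem[Shi81]{Shi81} T. Shioda, \emph{On the Picard number of a complex projective variety}, Ann. Sci. \'Ecole Norm. Sup. 14 (1981).

\bibitem[Ter85]{Ter85} T. Terasoma, \emph{Complete intersections with middle Picard number $1$ defined over $\Q$}, Math. Z. 189 (1985).

\bibitem[Tsu02]{Tsu02} T. Tsuji, \emph{Semi-stable conjecture of Fontaine--Jannsen: a survey}, Ast\'erisque 279 (2002).

\end{thebibliography}

\end{document}
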